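\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{subsection}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\co}{\colon}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PU}{PU}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
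\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{The kernel of symplectic monodromy for hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the symplectic monodromy of smooth projective hypersurfaces of degree at least four is never faithful: in every dimension, its kernel contains a non-abelian free group. In particular, the fundamental group of the moduli space of quintic threefolds does not inject into the symplectic mapping class group. The same holds for divisors in an arbitrary projective manifold. We also show that symplectic monodromy fails to be faithful for every isolated hypersurface singularity of multiplicity at least five.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Symplectic monodromy}
Let $n\geq 1$, and let $U_{n,d}$ be the space of forms of degree $d$ that define a smooth hypersurface $X\subset\PP^{n+1}$. With the restriction of the Fubini--Study form, these hypersurfaces are all symplectomorphic. Parallel transport around a loop in $U_{n,d}$ gives a symplectomorphism of $X$, well defined up to symplectic isotopy.

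The group $\PGL_{n+2}(\CC)$ retracts onto $\PU(n+2)$, which preserves the Fubini--Study form. The construction therefore descends to the moduli stack $\cM_{n,d}=[\PP(U_{n,d})/\PGL_{n+2}(\CC)]$. It gives a classifying map $\cM_{n,d}\rightarrow B\Symp(X)$, and on fundamental groups the \emph{symplectic monodromy}
\begin{equation}\label{eq: monodromy}
\rho\co\pi_1(\cM_{n,d})\rightarrow\pi_0\Symp(X).
\end{equation}

The action of $\pi_1(\cM_{n,d})$ on the cohomology of $X$ factors through $\rho$, and it loses a great deal of information. Carlson--Toledo \cite{CT} proved that its kernel contains a non-abelian free group whenever $d\geq3$, apart from the case of plane cubics. Symplectic topology recovers some of what is lost. For example, when $n=2$ the square of the monodromy around a nodal surface is smoothly isotopic to the identity, but Seidel \cite{Sei08} showed that it is symplectically non-trivial for $d\geq 3$. Locally, Khovanov--Seidel \cite{KS} proved that nothing at all is lost for singularities of type $A$: the braid group injects into the symplectic mapping class group of the Milnor fiber, in every dimension.

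\subsection{The faithfulness problem}
The problem of deciding how close $\rho$ is to an isomorphism goes back to Donaldson \cite{Don}; see also \cite{Sei08,Smi}. This paper concerns one half of it.

\begin{question}\label{q: main}
Is the symplectic monodromy \eqref{eq: monodromy} injective?
\end{question}

We show that the answer is negative in every dimension, as soon as the degree is at least four.

\begin{thm}\label{thm: main}
Let $n\geq1$ and $d\geq4$. Then the kernel of $\rho\co\pi_1(\cM_{n,d})\rightarrow\pi_0\Symp(X)$ contains a non-abelian free group. In particular, $\cM_{n,d}\rightarrow B\Symp(X)$ is not a weak homotopy equivalence.
\end{thm}

\begin{example}[Quintic threefolds]
One way for a kernel to arise is that $\cM_{n,d}$ may be only an open part of a larger moduli space of smooth varieties. This happens in composite degree \cite{Mori}, and small loops around the missing locus then have trivial monodromy. It does not happen for quintics of dimension $n\geq3$: by Ottem--Schreieder \cite{OS}, their smooth specializations are again quintics. Thus for the quintic threefold, Theorem \ref{thm: main} concerns an entire connected component of the moduli space of polarized Calabi--Yau threefolds. The fundamental group of this component does not embed in the symplectic mapping class group via monodromy.
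\end{example}

\begin{remark}
Our method does not apply to cubics, and it gives no information on the surjectivity of $\rho$.
\end{remark}

\subsection{Further results}
The construction behind Theorem \ref{thm: main} takes place in a small ball, so it applies in other settings.

\subsubsection{Divisors in projective manifolds}
Theorem \ref{thm: main} will be deduced from the case $W=\PP^{n+1}$ of the following statement.

\begin{thm}\label{thm: ambient}
Let $W$ be a connected projective manifold of dimension $n+1\geq2$ with a K\"ahler form, let $A$ be a very ample line bundle on $W$, and let $d\geq4$. Let $U\subset\rH^0(W,A^d)$ be the set of sections with smooth divisor, and let $X$ be one such divisor. Then the kernel of the symplectic monodromy $\pi_1(U)\rightarrow\pi_0\Symp(X)$ contains a non-abelian free group.
\end{thm}

\subsubsection{Isolated singularities}
The theorem of Khovanov--Seidel does not extend to general singularities. We recall the definition of the local monodromy in \S\ref{ssec: settings}.

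\begin{thm}\label{thm: local}
Let $g\co(\CC^{n+1},0)\rightarrow(\CC,0)$, with $n\geq1$, be an isolated singularity of multiplicity at least five. Let $U$ be the complement of the discriminant in a versal unfolding of $g$, and let $X$ be the Milnor fiber. Then the kernel of the symplectic monodromy $\pi_1(U)\rightarrow\pi_0\Symp_c(X)$ contains an element of infinite order.
\end{thm}

\subsection{Methods}
Let $q=y_0^2+\cdots+y_n^2$ and consider the hypersurface
\[
(q-r)(q-s)=0
\]
in $\CC^{n+1}$, where $r$ and $s$ are distinct non-zero numbers. It is the disjoint union of two affine quadrics. Let $\tau$ be the loop in which $r$ travels around $0$. Its monodromy is a Dehn twist in the first quadric. Let $\mu$ be the loop in which $s$ travels around $r$. It does not move the first quadric at all, so its monodromy commutes with that of $\tau$.

We implant a small perturbation of this picture into a family of smooth projective hypersurfaces. We have no control over the monodromy of $\mu$ outside a small ball, and we need none, because the Dehn twist is supported inside the ball. Hence the commutator of $\mu$ and $\tau$ lies in the kernel of $\rho$.

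It remains to see that this commutator is non-trivial. Although $\mu$ fixes the vanishing sphere, it sweeps the second quadric across the ball which that sphere bounds in $\CC^{n+1}$. This is recorded by the homology of the complement of the hypersurface with coefficients in a rank one local system, or equivalently by a cyclic branched cover. We exhibit two homology classes on whose span the commutator acts with infinite order. An Euler integral shows that these classes survive in the global complement. Finally, Deligne's semisimplicity theorem and the Tits alternative turn one element of infinite order into a free subgroup.

\subsection{Related work}

\subsubsection{Projective hypersurfaces}
The idea of detecting elements of $\pi_1(U_{n,d})$ in the homology of cyclic covers is due to Carlson--Toledo \cite{CT}. Since the cohomological monodromy factors through $\rho$, Theorem \ref{thm: main} locates free subgroups in a smaller kernel than theirs, for $d\geq4$.

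For $n=1$, symplectic and smooth isotopy agree, and the kernel for plane quartics was already studied by Kuno \cite{Kuno} and Harris \cite{Har}. It comes from the hyperelliptic curves, which appear when a quartic degenerates to a double conic. Quartic surfaces have an analogous degeneration to a double quadric, and we claim no novelty for the existence of a kernel in these two cases. Our local model is an affine version of this classical degeneration. The point is that it can be used in any degree, with no smooth limit of the whole hypersurface. We are not aware of an earlier proof of non-injectivity for hypersurfaces of prime degree $d\geq5$ and dimension $n\geq3$.

\subsubsection{Singularities}
In addition to \cite{KS}, faithfulness for the Kleinian singularities follows from work of Brav--Thomas \cite{BT}. For plane curve singularities, non-injectivity was discovered by Wajnryb \cite{Waj} and studied in general by Portilla Cuadrado--Salter \cite{PS}. Those arguments use the topology of surfaces, whereas Theorem \ref{thm: local} holds in all dimensions.

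\subsection{Organization of the paper}
In \S\ref{sec: notation} we fix notation and recall the symplectic Picard--Lefschetz theorem. In \S\ref{sec: families} we construct the loops $\mu$ and $\tau$. We prove that their symplectic monodromies commute in \S\ref{sec: commute}, and that their commutator has infinite order in \S\ref{sec: twisted}. The theorems are deduced in \S\ref{sec: proofs}.

\section{Notation}\label{sec: notation}

We fix $n\geq1$.

\subsection{The model}
We write $|y|$ for the Hermitian norm on $\CC^{n+1}$ and $B_R$ for the open ball of radius $R$ about the origin. Covectors are given the operator norm. Put
\[
q(y)=y_0^2+\cdots+y_n^2,\qquad P_{r,s}(u)=(u-r)(u-s).
\]
Note that $|q|\leq|y|^2$ and $|dq|=2|y|$. The parameters $(r,s)$ will range over the compact set
\[
K=\{|r|\leq2,\ s=3\}\ \cup\ \{r=2,\ |s-2|=1\}.
\]
On $K$ we have
\begin{equation}\label{eq: K bounds}
|r-s|\geq1,\qquad 1\leq|r+s|\leq5,\qquad |rs|\leq6.
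\end{equation}
Let $K^*=K\setminus\{(0,3)\}$, with base point $(2,3)$. It contains the loops
\[
\tau(t)=(2e^{2\pi it},3),\qquad \mu(t)=(2,2+e^{2\pi it}),\qquad t\in[0,1].
\]

\subsection{The two settings}\label{ssec: settings}
We treat Theorems \ref{thm: ambient} and \ref{thm: local} together. In each setting there is a K\"ahler manifold $W$, a point $p\in W$ with local coordinates $x=(x_0,\ldots,x_n)$, and a space $\Lambda$ of equations. Each $F\in\Lambda$ has a zero scheme $X_F\subset W$ and a local expression $f(x)$ near $p$. We let $U\subset\Lambda$ be the set of $F$ for which $X_F$ is a smooth hypersurface.

\subsubsection*{The projective setting}
Let $W,A,d$ be as in Theorem \ref{thm: ambient}, and let $\Lambda=\rH^0(W,A^d)$. Choose $p\in W$ and a section $w$ of $A$ with $w(p)\neq0$. Since $A$ is very ample, we may choose sections $w_0,\ldots,w_n$ vanishing at $p$ such that the functions $x_i=w_i/w$ are local coordinates, orthonormal at $p$. We put $f=F/w^d$. Every polynomial in $x$ of degree at most $d$ is of this form.

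\subsubsection*{The local setting}
Let $g$ be as in Theorem \ref{thm: local}, let $W\subset\CC^{n+1}$ be a closed Milnor ball with the standard K\"ahler form, and let $p=0$. Any versal unfolding is a product of a miniversal one with a ball, so we may work with a convenient one. We take $\Lambda$ to be a small ball about $g$ in the affine space
\[
g+\{\text{polynomials of degree}\leq N\},
\]
where $N\geq4$ is large enough for this unfolding to be versal. We put $f=F$. Since $\Lambda$ is small, every $X_F$ is transverse to $\partial W$ and smooth outside the inner ball $\frac12W$.

To define compactly supported monodromy, choose a cutoff function $\psi$ that equals $1$ on $\frac12W$ and $0$ near $\partial W$. For $F\in U$, the zero set of $g+\psi\cdot(F-g)$ is a symplectic submanifold. It agrees with $X_F$ on $\frac12W$ and is independent of $F$ near $\partial W$. In symplectic statements it is understood to replace $X_F$, and all isotopies are supported away from the boundary.

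\subsection{Parallel transport}
A smooth one-parameter family $X_t$ of symplectic submanifolds of $W$ has a canonical connection: a point of $X_t$ moves in the direction symplectically orthogonal to $X_t$. Its parallel transport maps are symplectic wherever they are defined. This gives the monodromy $\rho$ in both settings. Where $X_t$ is cut out by a holomorphic function $h_t$, the direction of motion is also the metric normal, and the speed is
\begin{equation}\label{eq: speed}
|\partial_th_t|\,/\,|dh_t|,
\end{equation}
with norms taken in the K\"ahler metric. Multiplying the K\"ahler form by a positive constant does not change the connection.

We will use the symplectic Picard--Lefschetz theorem \cite{Arn}, \cite[Proposition 1.15]{Sei03} in the following form. (The latter reference works with exact fibers, but the argument is local near the critical point, and exactness is not needed for the statement below.)

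\begin{thm}[Picard--Lefschetz]\label{thm: PL}
Consider a symplectic Lefschetz fibration over the disc $\{|r|\leq2\}$, with compact fibers, trivial near their boundary, and with a single critical point, lying over $r=0$. Let $X$ be the fiber over $r=2$. Let $V\subset X$ be the set of points whose parallel transport along the segment from $2$ to $0$ converges to the critical point. Then $V$ is a Lagrangian sphere, and the monodromy around $\{|r|=2\}$ is symplectically isotopic to a Dehn twist along $V$. This twist can be taken to have compact support in any prescribed neighborhood of $V$.
\end{thm}

\section{Two parallel quadrics}\label{sec: families}

In this section we construct families of hypersurfaces over $K$ that resemble $\{P_{r,s}(q)=0\}$ in a small ball and have no unwanted singularities. We first treat affine quartics, and then implant these in $W$ by rescaling.

\subsection{A family of quartics}
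For $0<\epsilon<1/24$, put
\[
Q_\epsilon=q^2+\epsilon\sum_i y_i^4,\qquad
p_{r,s}=P_{r,s}(q)+\epsilon\sum_iy_i^4=Q_\epsilon-(r+s)q+rs.
\]
By a \emph{singular zero} of a function we mean a common zero of the function and its differential.

\begin{lemma}\label{lem: quartic}
The origin is the only critical point of $Q_\epsilon$. For $(r,s)\in K$, the polynomial $p_{r,s}$ has no singular zero away from the origin.
\end{lemma}

\begin{proof}
We have $\partial_ip_{r,s}=2y_i(2q-r-s+2\epsilon y_i^2)$. Suppose that $y$ is a critical point with exactly $k\geq1$ non-zero coordinates. Their squares are all equal, hence equal to $q/k$. Therefore
\[
2(1+\epsilon/k)\,q=r+s,\qquad p_{r,s}(y)=(1+\epsilon/k)\,q^2-(r+s)q+rs.
\]
If $r=s=0$, the first equation forces $q=0$ and so $y=0$, a contradiction. This proves the assertion about $Q_\epsilon$. In general, if $p_{r,s}(y)=0$ then $(r+s)^2=4(1+\epsilon/k)rs$, that is, $(r-s)^2=4\epsilon rs/k$. On $K$ this contradicts \eqref{eq: K bounds}.
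\end{proof}

\begin{lemma}\label{lem: stable}
Fix $\epsilon$ and $R>0$. There is $\theta>0$ with the following property. If $E'$ is holomorphic on $B_{2R}$ and $|E'(y)|\leq\theta|y|^3$, then for $(r,s)\in K$ the function $p_{r,s}+E'$ has no singular zero with $0<|y|\leq R$.
\end{lemma}

\begin{proof}
Cauchy's estimate on discs of radius $|y|/2$ gives $|dE'|\leq7\theta|y|^2$ for $|y|\leq R$. Since $|r+s|\geq1$, we have $|d(p_{r,s}+E')|\geq2|y|-O(|y|^2)$, uniformly for $(r,s)\in K$ and $\theta\leq1$. So there is a fixed ball about the origin containing no other critical point. On the rest of $\overline B_R$, the function $|p_{r,s}|+|dp_{r,s}|$ has a positive lower bound, by Lemma \ref{lem: quartic} and compactness. It suffices to take $\theta$ small compared with this bound.
\end{proof}

\subsection{Implanting the model}

\begin{defn}\label{def: close}
Let $c>0$. A family $F_{r,s}\in\Lambda$, defined for $(r,s)\in K$ and polynomial in $(r,s)$, is \emph{$c$-close to the model} if there is $\lambda>0$ such that the following hold. In the coordinates $y=x/\lambda$, the ball $B_3$ lies in the coordinate chart (and in $\frac12W$, in the local setting), and:
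\begin{enumerate}
\item On $B_3$, up to a non-zero constant factor independent of $(r,s)$,
\[
f_{r,s}=P_{r,s}(q(y))+E(y),
\]
where $E$ is holomorphic, independent of $(r,s)$, and satisfies $|E(y)|\leq c|y|^3$.
\item On $B_3$, a constant multiple of the K\"ahler metric lies between $1-c$ and $1+c$ times the Euclidean metric.
\item For every $(r,s)\in K$, the hypersurface $X_{r,s}:=X_{F_{r,s}}$ is smooth away from $p$.
\end{enumerate}
\end{defn}

By (1), the point $p$ lies on $X_{r,s}$ only when $r=0$. Such a family therefore maps $K^*$ into $U$. We again write $\mu,\tau\in\pi_1(U)$ for the images of the two loops.

\begin{prop}\label{prop: existence}
In both settings, for every $c>0$ there is a family which is $c$-close to the model.
\end{prop}

\begin{proof}
Choose $\epsilon$ with $0<\epsilon<\min(1/24,c/6)$. By Lemma \ref{lem: quartic} and homogeneity, there is $\kappa>0$ with $|dQ_\epsilon|\geq3\kappa|y|^3$. Choose $R>3$ with $\kappa R^2>10$, and then $\theta\leq c/2$ as in Lemma \ref{lem: stable}.

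\emph{Step 1: a quadruple point.} We claim that there is $F_0\in\Lambda$, with $X_{F_0}$ smooth away from $p$, such that
\[
f_0=t_0\bigl(Q(x)+O(|x|^5)\bigr)
\]
for a constant $t_0\neq0$ and a quartic form $Q$ as close to $Q_\epsilon$ as we wish.

In the projective setting, consider the sections of $A^d$ vanishing to order at least $4$ at $p$. This linear system has no base point other than $p$, because $A$ is very ample and $d\geq4$. It contains $w^dQ_\epsilon(x)$. By Bertini's theorem, a general nearby member has the required properties, with $t_0=1$.

In the local setting, take $f_0=g+t_0Q$ with $t_0$ small, recalling that $g=O(|x|^5)$. Quartic forms have no common zero other than the origin. By Sard's theorem, the zero set of $f_0$ is therefore smooth away from the origin for almost every $Q$. This proves the claim.

We take $Q$ so close to $Q_\epsilon$ that $|dQ|\geq2\kappa|y|^3$, and that $|Q-Q_\epsilon|\leq\frac\theta2|y|^3$ on $B_{2R}$. To simplify notation we divide all equations by $t_0$. Choose $\delta>0$ such that $|df_0|\geq\kappa|x|^3$ for $|x|\leq\delta$.

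\emph{Step 2: unfolding.} For small $\lambda>0$, define $F_{r,s}\in\Lambda$ by
\[
f_{r,s}(x)=f_0(x)-\lambda^2(r+s)\,q(x)+\lambda^4rs.
\]
In the coordinates $y=x/\lambda$ we have $\lambda^{-4}f_{r,s}=p_{r,s}(y)+E'(y)$, where
\[
E'(y)=\lambda^{-4}f_0(\lambda y)-Q_\epsilon(y)=Q(y)-Q_\epsilon(y)+O(\lambda|y|^5).
\]
For small $\lambda$ this satisfies $|E'|\leq\theta|y|^3$ on $B_{2R}$. Condition (1) follows, with $E=\epsilon\sum y_i^4+E'$. Condition (2) holds for small $\lambda$ because the coordinates are orthonormal at $p$.

We check (3) in three regions. For $0<|x|\leq R\lambda$, it follows from Lemma \ref{lem: stable}. For $R\lambda\leq|x|\leq\delta$, the bounds \eqref{eq: K bounds} give
\[
|df_{r,s}|\geq\kappa|x|^3-10\lambda^2|x|>0.
\]
The complement of $\{|x|<\delta\}$ in $W$ is compact and $X_{F_0}$ is smooth there. Since $F_{r,s}\rightarrow F_0$ uniformly on $K$ as $\lambda\rightarrow0$, the same is true of $X_{r,s}$ for small $\lambda$.
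\end{proof}

\section{Commuting monodromies}\label{sec: commute}

In this section we show that $\rho(\mu)$ and $\rho(\tau)$ commute. We consider a family which is $c$-close to the model, work in the coordinates $y$, and put $X=X_{2,3}$. The symbol $o(1)$ denotes a quantity that tends to $0$ with $c$, uniformly over all such families. By Cauchy's estimate, $|dE|\leq7c|y|^2$ on $B_2$.

\subsection{Locating the vanishing cycle}
On $B_{3/2}$ we have $|q-3|\geq3/4$. There the hypersurface $X_{r,3}$ is the level set $\{h=r\}$ of the holomorphic function
\[
h=q+\frac{E}{q-3}=q+O(|y|^3).
\]
This function has a non-degenerate critical point at the origin. Together with Definition \ref{def: close}(3), this shows that the $X_{r,3}$ form a Lefschetz fibration over $\{|r|\leq2\}$ with a single critical point. Let $V\subset X$ be its vanishing cycle, as in Theorem \ref{thm: PL}. Put
\[
\Omega=\{y\in B_2 : |q(y)-2|<1/2\},\qquad X^\circ=X\cap\Omega\cap B_{3/2}.
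\]

\begin{lemma}\label{lem: location}
If $c$ is sufficiently small, then $V\subset X^\circ$.
\end{lemma}

\begin{proof}
On $B_{3/2}$ we have $|h|\leq(1+o(1))|y|^2$ and $|dh|\geq(2-o(1))|y|$. Hence $|dh|\geq(2-o(1))\sqrt{|h|}$.

Let $y(r)$, for $0<r\leq2$, be the parallel transport of a point of $V$. It converges to the origin as $r\rightarrow0$. As long as it stays in $B_{3/2}$, formula \eqref{eq: speed} and Definition \ref{def: close}(2) give
\[
|y'(r)|\leq\frac{1+o(1)}{2\sqrt r},\qquad\text{so that}\qquad |y(r)|\leq(1+o(1))\sqrt r.
\]
Since $\sqrt2<3/2$, the trajectory never leaves $B_{3/2}$ when $c$ is small. At its endpoint we have $h=2$, and so $|q-2|=o(1)$.
\end{proof}

\subsection{Contracting the loop on one sheet}
Let $\phi\co X\rightarrow X$ be the parallel transport around $\mu$.

\begin{lemma}\label{lem: contraction}
If $c$ is sufficiently small, then there is a smooth family of symplectic open embeddings $\phi_\sigma\co X^\circ\rightarrow X$, for $\sigma\in[0,1]$, such that $\phi_0$ is the inclusion and $\phi_1=\phi|_{X^\circ}$.
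\end{lemma}

\begin{proof}
Write $s(t)=2+e^{2\pi it}$. On $\Omega$ we have $|q-s(t)|>1/2$. We may therefore define holomorphic functions on $\Omega$ by
\[
h_{t,\sigma}=q-2+(1-\sigma)\frac{E}{q-3}+\sigma\frac{E}{q-s(t)},\qquad t,\sigma\in[0,1].
\]Let $N_{t,\sigma}\subset\Omega$ be the zero set of $h_{t,\sigma}$. Then
\[
N_{0,\sigma}=N_{1,\sigma}=N_{t,0}=X\cap\Omega,\qquad N_{t,1}=X_{2,s(t)}\cap\Omega.
\]
On $\Omega$ we have $|dq|\geq2$. Moreover $h_{t,\sigma}-(q-2)$, its differential, and $\partial_th_{t,\sigma}$ are all $o(1)$. For small $c$, it follows that $N_{t,\sigma}$ is a smooth complex hypersurface contained in $\{|q-2|\leq1/4\}$. It also follows, by \eqref{eq: speed}, that parallel transport in the $t$-direction has Euclidean speed at most $1/4$.

A trajectory starting in $X^\circ$ thus remains in the compact subset $\{|y|\leq7/4,\ |q-2|\leq1/4\}$ of $\Omega$, and exists for all $t\in[0,1]$. Let $\phi_\sigma$ be the resulting map from $X^\circ\subset N_{0,\sigma}$ to $N_{1,\sigma}\subset X$. For $\sigma=0$ the family is constant, and for $\sigma=1$ it is the part of the family over $\mu$ lying in $\Omega$.
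\end{proof}

\begin{prop}\label{prop: commute}
If $c$ is sufficiently small, then $\mu\tau\mu^{-1}\tau^{-1}$ lies in the kernel of $\rho$.
\end{prop}

\begin{proof}
By Theorem \ref{thm: PL} and Lemma \ref{lem: location}, the class $\rho(\tau)$ is represented by a symplectomorphism $D$ with compact support in $X^\circ$. Define $D_\sigma$ to be $\phi_\sigma D\phi_\sigma^{-1}$ on the open set $\phi_\sigma(X^\circ)$, and the identity elsewhere. This is a compactly supported symplectic isotopy from $D_0=D$ to $D_1=\phi D\phi^{-1}$.
\end{proof}

\section{Twisted homology of the complement}\label{sec: twisted}

We now construct a linear representation of $\pi_1(U)$ in which $\mu$ and $\tau$ do not commute. We define it in \S\ref{ssec: local system}, compute in the unperturbed model in \S\S\ref{ssec: cycles}--\ref{ssec: period}, and return to $W$ in \S\ref{ssec: perturb}. The calculation in the model is a form of the classical calculation of hypergeometric monodromy, cf.\ \cite{DM}.

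\subsection{The local system}\label{ssec: local system}
In the local setting, put $d=4$. In both settings, choose an integer $m\geq n+2$, and set $\alpha=m/d$ and $\zeta=e^{-2\pi i\alpha}$. Since $d\geq4$, we can and do arrange that
\begin{equation}\label{eq: zeta}
\operatorname{Re}\zeta<0\ \text{ if $n$ is even},\qquad \zeta\neq\pm1\ \text{ if $n$ is odd}.
\end{equation}
In particular $\alpha\notin\Z$.

The branches of $f^{-\alpha}$ span a rank one local system $\cL$ of holomorphic functions on $W\setminus X_F$. In the projective setting, this means the branches of $w^mF^{-m/d}$, which are holomorphic along $\{w=0\}$ as well. The local system $\cL$ is defined on the total space of the family of complements over $U$, and that family is a locally trivial fibration. Hence the groups
\[
\cH_F=\rH_{n+1}(W\setminus X_F;\cL)
\]
form a local system $\cH$ on $U$.

The form $dx=dx_0\wedge\cdots\wedge dx_n$ has a pole of order at most $n+2$ along $\{w=0\}$ in the projective setting. Since $m\geq n+2$, in both settings every branch of $f^{-\alpha}dx$ is a holomorphic form of top degree on $W\setminus X_F$, hence is closed. Integration defines a linear functional
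\[
\Per\co\cH_F\rightarrow\CC.
\]

\subsection{Cycles in the model}\label{ssec: cycles}
For $(r,s)\in K^*$ let
\[
C_{r,s}=\{y\in B_2:P_{r,s}(q(y))\neq0\},
\]
with the local system $\cL_0$ spanned by the branches of $P_{r,s}(q)^{-\alpha}$. Let $\gamma$ be a loop based at $0$ in the punctured disc
\[
\Delta_{r,s}=\{v\in\CC:|v|<2,\ v^2\neq r,s\}.
\]
Let $S^n\subset\RR^{n+1}$ be the unit sphere. Since $q(v\xi)=v^2$ for $\xi\in S^n$, the formula $(t,\xi)\mapsto\gamma(t)\xi$ defines a map $[0,1]\times S^n\rightarrow C_{r,s}$. It sends both ends to the origin, so it factors through the suspension $S^{n+1}$, which is simply connected. A choice of $(rs)^{-\alpha}$ at $t=0$ trivializes the pullback of $\cL_0$, and we obtain a class
\[
\Sigma(\gamma)\in\rH_{n+1}(C_{r,s};\cL_0).
\]
When $r$ and $s$ are positive, we always choose the positive value of $(rs)^{-\alpha}$.

The class $\Sigma(\gamma)$ depends only on the based homotopy class of $\gamma$. Let $\chi(\gamma)$ be the factor by which $P_{r,s}(v^2)^{-\alpha}$ is multiplied along $\gamma$, and let $\eta=(-1)^{n+1}$ be the degree of the antipodal map of $S^n$. Directly from the definition,
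\begin{equation}\label{eq: cocycle}
\Sigma(\gamma\gamma')=\Sigma(\gamma)+\chi(\gamma)\Sigma(\gamma'),\qquad\Sigma(-\gamma)=\eta\,\Sigma(\gamma).
\end{equation}
Here $\gamma\gamma'$ traverses $\gamma$ first, and $-\gamma$ is the image of $\gamma$ under $v\mapsto-v$. The first identity implies
\begin{equation}\label{eq: conjugation}
\Sigma(\beta\gamma\beta^{-1})=\chi(\beta)\Sigma(\gamma)+(1-\chi(\gamma))\Sigma(\beta).
\end{equation}

Suppose that $0<r\leq2$ and $s=3$. Let $\gamma_1$ be the loop which runs along the positive real axis towards $\sqrt r$, encircles it counterclockwise, and returns. Let $\gamma_2$ be the similar loop around $\sqrt s$, passing just above $\sqrt r$ on the way out and on the way back. Then $\chi(\gamma_1)=\chi(\gamma_2)=\zeta$, and $\gamma_1\gamma_2$ is homotopic to a simple loop enclosing $\sqrt r$ and $\sqrt s$. Put
\[
a=\Sigma(\gamma_1),\qquad b=\Sigma(\gamma_2),\qquad e=b-a.
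\]

\subsection{Monodromy in the model}
Given a path $(r(t),s(t))$ in $K^*$, we say that it \emph{carries} a class in the initial fiber to a class in the final fiber if the two become equal in the homology, with coefficients in $\cL_0$, of
\[
\{(t,y):t\in[0,1],\ y\in C_{r(t),s(t)}\}.
\]

\begin{lemma}\label{lem: matrices}
The loops $\tau$ and $\mu$ carry the classes $a$ and $e$ as follows:
\begin{equation}\label{eq: matrices}
\begin{aligned}
\tau&\co & a&\mapsto\eta\zeta\,a, & e&\mapsto e+(1-\eta)\,a,\\
\mu&\co & a&\mapsto a+\zeta(1-\zeta)\,e,\quad & e&\mapsto\zeta^2e.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
To carry $\Sigma(\gamma)$ along a path, we move $\gamma$ by an isotopy of the disc which fixes $0$ and follows the four punctures, and we continue $(rs)^{-\alpha}$ analytically.

Along $\tau$, the number $(rs)^{-\alpha}$ is multiplied by $\zeta$. The isotopy rotates a disc of radius slightly more than $\sqrt2$ counterclockwise through the angle $\pi$, and is the identity near $\pm\sqrt3$. It takes $\gamma_1$ to $\gamma_1':=-\gamma_1$. The tail of $\gamma_2$ is taken to a path which leaves $0$ below the negative real axis, passes clockwise around $-\sqrt2$, and reaches $\sqrt3$ through the upper half plane. So $\gamma_2$ is taken to $\gamma_1'^{-1}\gamma_2\gamma_1'$. By \eqref{eq: cocycle} we have $\Sigma(\gamma_1'^{-1})=-\zeta^{-1}\eta a$, and \eqref{eq: conjugation} gives
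\[
a\mapsto\eta\zeta a,\qquad b\mapsto b-\eta(1-\zeta)a.
\]

Along $\mu$, the number $(rs)^{-\alpha}$ returns to itself, as $s$ does not wind around $0$. In the right half plane, the isotopy is a counterclockwise full twist of the two punctures $\sqrt2$ and $\sqrt3$. It takes $\gamma_i$ to $\beta\gamma_i\beta^{-1}$, where $\beta=\gamma_1\gamma_2$. Since $\Sigma(\beta)=a+\zeta b$, we obtain
\[
a\mapsto\zeta^2a+(1-\zeta)(a+\zeta b),\qquad b\mapsto\zeta^2b+(1-\zeta)(a+\zeta b).
\]
Substituting $b=a+e$ gives \eqref{eq: matrices}.
\end{proof}

The matrices of \eqref{eq: matrices}, with respect to the pair $(a,e)$, are
\[
\sT=\begin{pmatrix}\eta\zeta&1-\eta\\0&1\end{pmatrix},\qquad
\sM=\begin{pmatrix}1&0\\ \zeta(1-\zeta)&\zeta^2\end{pmatrix}.
\]

\begin{lemma}\label{lem: linear algebra}
The commutator of $\sM$ and $\sT$ has infinite order. Every non-zero subspace of $\CC^2$ which is stable under $\sM$ and $\sT$ contains the second basis vector.
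\end{lemma}

\begin{proof}
Suppose that $n$ is odd, so that $\eta=1$. Then $\sT$ is diagonal with distinct eigenvalues, while $\sM$ is lower triangular and not diagonal. Their commutator is therefore unipotent and non-trivial. Their only common eigenline is spanned by the second basis vector.

Suppose that $n$ is even, so that $\eta=-1$. A direct calculation gives
\[
\det(\sM\sT-\sT\sM)=2\zeta(1-\zeta)^2(1+\zeta^2),\qquad\det(\sT\sM)=-\zeta^3.
\]
A $2\times2$ matrix $C$ of determinant $1$ satisfies $\tr C=2-\det(C-1)$. Writing $z=\zeta+\zeta^{-1}$, we deduce that
\[
\tr(\sM\sT\sM^{-1}\sT^{-1})=2+2z(z-2).
\]
This exceeds $2$, since $z<0$ by \eqref{eq: zeta}. So the commutator has a real eigenvalue greater than $1$. In particular it is not unipotent, and hence $\sM$ and $\sT$ have no common eigenline.
\end{proof}

\begin{remark}
Modulo $1-\zeta$, the matrix $\sM$ is the identity. This is the behavior that Smith theory suggests: the hypersurface is the fixed locus of the deck group on its cyclic branched cover, and $\mu$ does not move the vanishing cycle there. We will not use this observation.
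\end{remark}

\subsection{A non-vanishing period}\label{ssec: period}
Let $\Per_0$ be the functional on $\rH_{n+1}(C_{r,s};\cL_0)$ given by integrating $P_{r,s}(q)^{-\alpha}dy$.

\begin{lemma}\label{lem: period}
There exists $r_0\in(3/2,2]$ such that $\Per_0(e)\neq0$ at $(r,s)=(r_0,3)$.
\end{lemma}

\begin{proof}
The pullback of $dy$ under $(v,\xi)\mapsto v\xi$ is the product of $v^ndv$ with the volume form of $S^n$. Hence
\begin{equation}\label{eq: loop integral}
\Per_0(e)=\vol(S^n)\Bigl(\int_{\gamma_2}-\int_{\gamma_1}\Bigr)v^nP_{r,s}(v^2)^{-\alpha}\,dv.
\end{equation}
The right side is an entire function of $\alpha$. For $\operatorname{Re}\alpha<1$ we may collapse the loops onto the real axis. Putting $u=v^2$, we find that it equals
\[
\tfrac12\vol(S^n)(1-e^{-2\pi i\alpha})\,e^{\pi i\alpha}\int_r^su^{(n-1)/2}\bigl((u-r)(s-u)\bigr)^{-\alpha}\,du.
\]
For $s=3$ and $3/2<r\leq2$ we have $0<s-r<r$, so we may expand $u^{(n-1)/2}$ in powers of $u-r$. The last integral then becomes
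\begin{equation}\label{eq: series}
r^{(n-1)/2}(s-r)^{1-2\alpha}\sum_{k\geq0}\binom{(n-1)/2}{k}\frac{\Gamma(k+1-\alpha)\Gamma(1-\alpha)}{\Gamma(k+2-2\alpha)}\Bigl(\frac{s-r}{r}\Bigr)^k.
\end{equation}
By analytic continuation, the resulting formula for \eqref{eq: loop integral} holds for all $\alpha\notin\Z$.

If $n$ is odd, then $2\alpha\notin\Z$ by \eqref{eq: zeta}, so the coefficient with $k=0$ in \eqref{eq: series} is non-zero. If $n$ is even, then no binomial coefficient vanishes, so the coefficients are non-zero for all large $k$. In both cases we have a non-zero power series in $(s-r)/r$, and it cannot vanish on a whole interval.
\end{proof}

\subsection{From the model to the hypersurface}\label{ssec: perturb}

\begin{prop}\label{prop: infinite order}
For a family which is $c$-close to the model, with $c$ sufficiently small, the element $\mu\tau\mu^{-1}\tau^{-1}$ acts on $\cH$ with infinite order.
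\end{prop}

\begin{proof}
Choose singular cycles representing $a$ and $e$ at $(2,3)$, and $e$ at $(r_0,3)$. Choose singular chains exhibiting the four relations of Lemma \ref{lem: matrices}, and one more exhibiting the fact that the segment from $(2,3)$ to $(r_0,3)$ carries $e$ to $e$. These choices are made in the model, independently of the family. Their supports are compact, so $|P_{r,s}(q)|$ has a positive lower bound on them.

For small $c$, the ratio $(P_{r,s}(q)+E)/P_{r,s}(q)$ is therefore uniformly close to $1$ on these supports. Hence the chains avoid the hypersurfaces $X_{r,s}$, and multiplication by the principal $(-\alpha)$th power of this ratio identifies $\cL_0$ with $\cL$ on them. We obtain classes $a,e\in\cH_{F_{2,3}}$ on which the monodromy of $\cH$ acts by \eqref{eq: matrices}.

The parallel transport of $e$ to $\cH_{F_{r_0,3}}$ is represented by the chosen cycle at $(r_0,3)$. Up to a non-zero constant, its period is the integral of $(P_{r_0,3}(q)+E)^{-\alpha}dy$ over that fixed cycle. As $c\rightarrow0$, this integral tends to $\Per_0(e)$, which is non-zero by Lemma \ref{lem: period}. So $e\neq0$ in $\cH_{F_{2,3}}$ for small $c$.

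Consider the linear map $\CC^2\rightarrow\cH_{F_{2,3}}$ sending the basis vectors to $a$ and $e$. It intertwines $\sM,\sT$ with $\mu,\tau$. Its kernel is thus a stable subspace which does not contain the second basis vector. By Lemma \ref{lem: linear algebra}, the map is injective, and the commutator has infinite order on its image.
\end{proof}

\section{Proofs of the main theorems}\label{sec: proofs}

We combine the two preceding sections. By Proposition \ref{prop: existence}, we may fix a family to which Propositions \ref{prop: commute} and \ref{prop: infinite order} both apply. In either setting, the element
\[
\mu\tau\mu^{-1}\tau^{-1}\in\pi_1(U)
\]
lies in $\ker\rho$ and acts with infinite order on $\cH$. In the local setting, this already proves Theorem \ref{thm: local}.

\subsection{Cyclic covers}
From now on we work in the projective setting. For $F\in U$, let $Y_F$ be the hypersurface $\{z^d=F\}$ in the total space of $A$. This is the cyclic cover of $W$ of degree $d$ branched along $X_F$. The varieties $Y_F$ form a smooth projective family over the smooth connected variety $U$.

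\begin{lemma}\label{lem: summand}
The local system $\cH$ is a direct summand of the local system with fibers $\rH_{n+1}(Y_F;\CC)$.
\end{lemma}

\begin{proof}
Identify $X_F$ with the ramification divisor in $Y_F$. Its complement $Z_F$ is an unramified cyclic cover of $W\setminus X_F$. On $Z_F$, the local system $\cL$ is trivialized by the function $(w/z)^m$, which transforms by a non-trivial character of the deck group since $d\nmid m$. Hence $\cH_F$ is the eigenspace of $\rH_{n+1}(Z_F;\CC)$ for a non-trivial character.

The deck group acts trivially on $\rH_j(Y_F,Z_F;\CC)\cong\rH_{j-2}(X_F;\CC)$ for every $j$. So the inclusion $Z_F\subset Y_F$ induces an isomorphism on every non-trivial eigenspace. These identifications are compatible with parallel transport in $F$.
\end{proof}

\subsection{Free subgroups}
We use two classical theorems. The first is due to Deligne \cite[Corollaire 4.2.9]{Del}: for a smooth projective family over a smooth connected complex variety, the Zariski closure of the monodromy group on (co)homology has semisimple identity component. The second is the Tits alternative \cite[Theorem 1]{Tits}: a linear group over a field of characteristic zero is either virtually solvable or contains a non-abelian free group.

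\begin{proof}[Proof of Theorem \ref{thm: ambient}]
Let $\Gamma$ and $\Gamma'$ be the images of $\pi_1(U)$ and $\ker\rho$ in $\GL(\rH_{n+1}(Y_F;\CC))$. Let $\mathbf G$ and $\mathbf G'$ be the identity components of their Zariski closures. By Lemma \ref{lem: summand} and the first paragraph of this section, $\Gamma'$ is infinite, so $\mathbf G'$ is non-trivial. Since $\Gamma'$ is normal in $\Gamma$, the group $\mathbf G'$ is normal in $\mathbf G$, which is semisimple by Deligne's theorem. Hence $\mathbf G'$ is not solvable, and $\Gamma'$ is not virtually solvable.

By the Tits alternative, $\Gamma'$ contains a free group on two generators. Any lifts of these generators to $\ker\rho$ freely generate a subgroup of $\ker\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Apply Theorem \ref{thm: ambient} with $W=\PP^{n+1}$ and $A=\mathcal O(1)$. We obtain a non-abelian free subgroup of $\pi_1(U_{n,d})$ with trivial symplectic monodromy. The kernels of the two maps
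\[
\pi_1(U_{n,d})\rightarrow\pi_1(\PP(U_{n,d}))\rightarrow\pi_1(\cM_{n,d})
\]
are quotients of $\pi_1(\CC^\times)$ and $\pi_1(\PGL_{n+2}(\CC))$, respectively. So the composite has solvable kernel. A non-abelian free group has no non-trivial solvable normal subgroup, and therefore our subgroup injects into $\pi_1(\cM_{n,d})$.
\end{proof}

\end{document}
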